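# Santa Claus and Weighted Nash Social Welfare: Matching the Demand-Query Lower Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give randomized polynomial-time $O(\sqrt{n/\log n})$-approximations for max-min allocation and weighted Nash social welfare among $n$ subadditive agents, using demand queries. This improves the $O(\sqrt n)$ bounds of Chen, Feng, Hu, Li and Zhang and matches their query lower bound. The optimal worst-case ratio for both problems is therefore $\Theta(\sqrt{n/\log n})$, which is below the integrality gap of the configuration LP. For max-min allocation with additive or submodular valuations, we improve $O(\sqrt n)$ to $O(n^\varepsilon)$ in polynomial time, for any number of items.

## 1. Introduction

A set $M$ of $m$ items is to be divided among a set $N$ of $n$ agents with normalized monotone valuations $v_i$. *Max-min allocation* (Santa Claus) maximizes $\min_i v_i(A_i)$. Given positive weights $w_i$ of sum one, *weighted Nash social welfare* maximizes $\mathrm{NSW}=\prod_i v_i(A_i)^{w_i}$.

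### Previous results

The best polynomial-time ratios in terms of $n$ are due to Chen, Feng, Hu, Li and Zhang [CFHLZ].

* For max-min allocation they obtain $O(\sqrt n)$, for additive valuations, submodular valuations with value queries, and subadditive valuations with demand queries. This matches the gap of the configuration LP [BS].
* For subadditive weighted NSW they obtain $O(\Gamma(w))$, where $\Gamma(w)=\prod_i(nw_i)^{w_i/2}\le\sqrt n$. This also matches the LP gap.
* They prove that polynomially many demand queries cannot beat $\Omega(\sqrt{n/\log n})$ for either problem. For prescribed weights, their NSW lower bound (Section 5.4 there) is $\Omega(\Lambda(w))$, where
$$\Lambda(w)=\prod_i\max\{1,\,nw_i/\log n\}^{w_i/2}.$$

They leave a factor $\sqrt{\log n}$ open. In terms of the number of *items*, $O(m^\varepsilon)$-approximations for max-min allocation are known for additive [CCK] and submodular [BMR] valuations. For additive valuations, [CCK] also obtain $n^\varepsilon$ in quasi-polynomial time.

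### New results

**Theorem 1.** For every integer $1\le k\le n^{0.01}$, subadditive max-min allocation has a randomized $O(\sqrt{n/k})$-approximation that uses demand queries and runs in time $2^{O(k)}\cdot\mathrm{poly}$. In particular, it has a polynomial-time $O(\sqrt{n/\log n})$-approximation.

**Theorem 2.** For every integer $k\ge1$, there is a randomized demand-query algorithm for subadditive valuations, running in time $2^{O(k)}\cdot\mathrm{poly}$, with $\mathbb E[\mathrm{NSW}]\ge \mathrm{OPT}/O(\Gamma_k(w))$, where
$$\Gamma_k(w)=\prod_i\Big(\sqrt{nw_i/k}+\log^{10}(2+nw_i)\Big)^{w_i}.$$
In particular, weighted NSW has a polynomial-time $O(\sqrt{n/\log n})$-approximation.

**Theorem 3.** For every fixed $\varepsilon>0$, submodular max-min allocation has a randomized polynomial-time $O(n^\varepsilon)$-approximation using value queries.

The max-min algorithms succeed with probability at least $3/4$. By the lower bounds of [CFHLZ], the ratio $O(\sqrt{n/\log n})$ is optimal for both subadditive problems.

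Theorem 2 also nearly settles each individual weight vector. Take $k=\lceil\log n\rceil$, and let $\omega$ be the total weight of agents with $2<nw_i<\log^2n$. Comparing factor by factor gives
$$\Gamma_k(w)=O\big(\Lambda(w)\,(\log\log n)^{10\omega}\big).$$
The ratio is thus optimal when $\omega=0$, and always within $O((\log\log n)^{10})$ of optimal. We do not remove this last factor. We also have $\Gamma_k(w)=O(\Gamma(w))$ for all $w$, because $\sum_{i:nw_i<1}w_i\ln\frac1{nw_i}\le1/e$. Constants are not optimized anywhere.

### Method

As in [BS, CCK, GKK], some agents receive one large item through a matching, and the others receive bundles. The *cost* of a set of items is the damage its removal does to the best matching. We construct several families of bundles, each of low cost, and then merge them (Section 3).

The difficult bundles lie among the at most $n$ items used by an optimal matching. We search for them by sampling items and keeping those that the matching can release cheaply. With probability $2^{-O(k)}/\mathrm{poly}(n)$, the sample contains an unusually large part of an optimal bundle, as in [SF]. Our main estimate, Proposition 10, shows that for most agents this part can actually be released. It uses an integral optimum, which is why it can beat the LP gap.

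Theorem 3 adapts the layered structure of [CCK] and the recursive pricing of [BMR]. The new point there is the removal of all dependence on $m$ from the ratio.

## 2. Standard tools

Logarithms are to base 2, and $\log^+x=\max\{0,\log x\}$. For a set function $\phi$, write $\phi(X\mid P)=\phi(P\cup X)-\phi(P)$. We often use $\sum_{a\in\mathbb Z}(1+a^2)^{-1}<4$.

As in [CFHLZ], values are rationals with numerator and denominator at most $2^\sigma$, and "polynomial" allows dependence on $\sigma$. Demand queries simulate value queries and demand queries restricted to a subset [CFHLZ, Appendix B]. We assume $\mathrm{OPT}>0$ and fix an optimal allocation $(O_i)$ for the analysis. For max-min allocation we may assume that $n$ exceeds any fixed constant, by the $O(n)$-approximation of [BBKS].

A subroutine works *reliably* if repetition makes its failure probability inverse-polynomially small. Unless stated otherwise, we condition on no such failure.

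We use two known algorithms.

**(K) Knapsack.** Given item prices and a budget, one can find in polynomial time an affordable set with at least a third of the best affordable value. This uses demand queries for subadditive functions [BDO] and value queries for submodular functions [Sv].

**(R) Feige's rounding** ([Fe], in the form proved in [CFHLZ, Section 3.7]). Suppose each agent has an explicit distribution on possibly empty bundles, and each item has total probability at most $1/2$. A polynomial-time procedure draws independent bundles $S_i$ from these distributions and returns disjoint sets $G_i\subseteq S_i$ with
$$\Pr[v_i(G_i)\ge v_i(S_i)/2\mid S_i]\ge1/4.$$

**Lemma 4.** Let $v$ be monotone and subadditive. Let $T_1,T_2,\dots$ be finitely many independent random sets, always of value at most $\nu$. If $\xi=v(\bigcup_cT_c)$ has mean at least $\mu$, then $\Pr[\xi\le\mu/4]\le2^{-\mu/(4\nu)}$.

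*Proof.* Let $\mathcal E=\{\xi\le\mu/4\}$, assumed nonempty. For an outcome $x$, put $d(x)=\min_{y,z\in\mathcal E}|\{c:x_c\notin\{y_c,z_c\}\}|$. Talagrand [Ta, Theorem 3.1.1] proved $\mathbb E\,2^d\le\Pr[\mathcal E]^{-2}$. Subadditivity gives $\xi\le\mu/2+\nu d$. By Jensen's inequality, $\mu/2\le\nu\,\mathbb Ed\le2\nu\log(1/\Pr[\mathcal E])$. ∎

**Lemma 5.**

(a) Suppose that for every positive probability vector on $u$ resources, we can find an object whose loads lie in $[0,\rho]$ and have weighted average at most $K$, where $K\ge2$. Then we can find $R=\lceil\rho\log2u\rceil$ such objects whose mean load on every resource is at most $2K$.

(b) Let $\phi$ be normalized, monotone and submodular, and let $J$ be a random set with marginals $z_e$. If $J'$ contains each $e$ independently with probability $\eta z_e$, where $\eta\le1$, then $\mathbb E\phi(J')\ge\frac\eta{1+\eta}\mathbb E\phi(J)$.

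*Proof.* (a) Use multiplicative weights [PST]. After each object, multiply the weight of each resource by $1+\text{load}/\rho$. A resource with total load $\ell$ satisfies $2^{\ell/\rho}\le u(1+K/\rho)^R$. Hence $\ell/R\le1+K/\ln2\le2K$.

(b) By submodularity,
$$\mathbb E\phi(J')\ge\sum_e\eta z_e\,\mathbb E\phi(e\mid J'-e)\ge\eta\big(\mathbb E\phi(J)-\mathbb E\phi(J')\big).\qquad∎$$

## 3. Costs and merging

Consider an edge-weighted bipartite graph between agents and items, in which agents may also have private *dummy* items. An *assignment* is a matching that covers all agents; we assume one exists. For $X\subseteq M$, let $\Phi(X)$ be the maximum weight of an assignment avoiding $X$. The *cost* of $X$ is
$$g(X)=\Phi(\emptyset)-\Phi(X)\in[0,\infty].$$

**The function $g$ is monotone and supermodular, and it does not increase when a dummy is added or its weight is raised.** This is the substitutes property of assignments [Sh]. To see it, let $\Psi(U)$ be the best weight using only items in $U$. For $X\subseteq U$ and $e\notin U$,
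$$\Psi(U+e)+\Psi(U\setminus X)\le\Psi(U)+\Psi((U\setminus X)+e).$$
Indeed, take optimal assignments for the left side and swap them along the alternating path from $e$, which avoids $X$. Raising a dummy's weight amounts to adding a better dummy.

A *batch* is a family of disjoint bundles, each labelled by an agent whom it *serves*. Its cost is the cost of the union of its bundles. Different batches may overlap.

**Lemma 6 (merging).** Suppose we are given batches of cost at most $c$, with integer *depths* $\ell_s$ satisfying $\sum_s2^{-\ell_s}\le1$. For a bundle $Q$ of agent $i$ in batch $s$, put
$$U_Q=v_i(Q)/(2\cdot8^{\ell_s}).$$
Assume that each item of $Q$ is worth at most $\nu_Q$ to $i$, where $0<\nu_Q\le U_Q$.

In polynomial time we can sample an assignment of expected weight at least $\Phi(\emptyset)-c$, and subsets $Q'\subseteq Q$ disjoint from it and from each other, such that
$$\Pr[v_i(Q')<U_Q]\le2^{1-U_Q/(2\nu_Q)},\qquad \mathbb E\log^+\frac{U_Q}{v_i(Q')}\le2 .$$

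The proof combines swap rounding [CVZ] with a variant of the heads and tails of [FHLZ].

*Proof.* Call the $2^{\ell_s}$ most valuable items of $Q$ its *heads*, and the rest its *tail*. The tail has value at least $v_i(Q)/2=8^{\ell_s}U_Q$.

By Kraft's inequality, there is a binary tree with batch $s$ at a leaf of depth at most $\ell_s$. Store at each leaf its batch and a best assignment avoiding it. We merge siblings from the bottom up.

Let the siblings hold assignments $\pi,\pi'$, and regard their unmatched items as separate copies. Each path of $\pi\triangle\pi'$ joins an item unmatched in $\pi$ to an item unmatched in $\pi'$. *Link* these two copies. Also link the two copies of each item unmatched in both.

Keeping one end of every link determines an assignment that avoids all kept items. On each path, use the matching that leaves the kept end free. On each cycle, toss a fair coin.

Next, pair up the remaining heads within each bundle. Links and pairs are two matchings, so their union consists of paths and even cycles. In each component, independently keep one of its two colour classes at random.

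Each agent takes its edge from either side with probability $1/2$, so the expected weight is averaged. Each bundle keeps exactly half its heads, so at least one head reaches the root.

Fix $Q$, let $\nu\in(0,\nu_Q]$ be its least head value, and put $y=U_Q/(2\nu)$. Tail items have degree one, so each component contains at most two of them. The kept and discarded parts of the tail have the same distribution. Hence the kept part has at least half the tail's value in expectation.

Apply Lemma 4 with bound $2\nu$. A tail of value at least $8^{t+1}U_Q$ keeps value $8^tU_Q$, except with probability $2^{-8^ty}$. Summing over $t\ge0$ bounds the failure probability by $2^{1-y}$; this bound is trivial if $y<1$. On failure a head remains, so the expected logarithmic loss is at most $2^{1-y}\log^+(2y)\le2$. ∎

## 4. Producing batches

Throughout, $H$ is a set of at most $n$ items and $F=M\setminus H$. In our applications $g(F)=0$.

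### 4.1 Bundles in $F$

**Lemma 7 (PACK).** We are given a matroid on the agents, integer weights $x_i\in[1,n]$, and targets $V_i>0$. Let $B$ be the largest weight of an independent set whose agents can receive disjoint subsets of $F$ of values at least $V_i$. In polynomial time we can reliably find a batch in $F$ that serves an independent set of weight at least $B/256$, with values at least $V_i/6$.

*Proof.* Try all $B\in\{1,\dots,n^2\}$. Given item prices of sum one, run (K) for each agent with budget $2x_i/B$. In an optimal solution, the agents whose bundles exceed their budgets weigh at most $B/2$. So the agents that find value $V_i/3$ include an independent set of weight at least $B/2$.

Take a minimal such set. It is a singleton or has weight below $B$. In either case its bundles have total price at most 2. Lemma 5(a) now gives a distribution on such sets $J$, with bundles, that has expected load at most 4 on every item.

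Scale each agent's bundle probabilities by $1/8$ and apply (R). Let $\phi$ be the weighted rank function, and let $\mu=\mathbb E\phi(J)\ge B/2$. By Lemma 5(b), the agents drawing nonempty bundles have expected $\phi$-value at least $\mu/9$. Those that keep less than half their value have expected weight at most $3\mu/32$.

The successful agents therefore have expected weighted rank at least $\mu/9-3\mu/32\ge B/128$. This rank is at most $n^2$, so polynomially many repetitions suffice. ∎

### 4.2 Bundles in $H$

**Parameters.** For an integer *size* $x\ge1$, an integer *offset* $a$, and $L\ge16$, define
$$\psi(x)=\lceil\sqrt{x/k}\,\rceil,\qquad r=\frac{2^ax}{\psi(x)},\qquad p=\frac r{Lx},\qquad q=\max\Big\{p,\ \frac1L\min\Big\{1,\frac{2^{|a|/2}}{\psi(x)}\Big\}\Big\}.\tag{1}$$
Call these parameters *admissible* if $L\le r\le x$. In that case $1/x\le p\le q\le1/L$. If $a\ge0$, then $q=p$. If $a<0$, then $qr\le2^{-|a|/2}k/L$ and $q/p\le2^{3|a|/2}$. In both cases,
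$$qr\ln(q/p)\le k,\qquad qr\le\max\{k,pr\}.\tag{2}$$

Call a set $X$ *$(r,W)$-robust* for $v$ if $|X|\le2r$ and $v(X\setminus Y)\ge W$ whenever $|Y|\le r$.

**Lemma 8.** Suppose $|X|\le x$ and $v(X)>0$. For some offset with $|a|\le\log2x$ and $r\le x$, the set $X$ has an $(r,\,v(X)/(4(1+a^2)))$-robust subset.

*Proof.* Let $\phi(t)$ be the largest value of at most $t$ items of $X$. As $a$ ranges over $\mathbb Z$, the differences $\phi(2r)-\phi(r)$ sum to $v(X)$. One of them is therefore at least $v(X)/(4(1+a^2))$. For this offset $1/2\le r<x$, so $|a|\le\log 2x$. By subadditivity, a set attaining $\phi(2r)$ is robust. ∎

**Tokens.** A *token* is an extra vertex on the agents' side of the graph, joined to one item by an edge of nonnegative weight. For a set $P$ of tokens, let $f(P)$ be the maximum weight of a matching that covers all agents and may use tokens of $P$. The function $f$ is monotone, and adding a token raises it by at most the token's weight. For disjoint token sets $P$, $X$ and $\{z\}$,
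$$0\le f(X\mid P)-f(X\mid P+z)\le\text{the largest weight in }X.\tag{3}$$

For the first inequality, take optimal matchings for $P\cup X+z$ and $P$, and swap them along the alternating path from $z$. This path contains no token of $X$, so we obtain matchings for $P\cup X$ and $P+z$.

For the second, do the same with $P+z$ and $P\cup X$. Tokens have degree one, so the path contains at most one token of $X$. Dropping its edge gives matchings for $P$ and $P\cup X+z$.

In particular, $f$ is submodular. For an item set $X$, write $X^\theta$ for fresh tokens of weight $\theta$, one on each item of $X$. When $g(Z)<\infty$, write $Z^\infty$ for tokens of a fixed weight so large that they are all matched in step 2 below.

**A trial** has inputs $v,Z,p,\theta,s$ and consists of three steps.

1. Sample $R\subseteq H$ by including each item independently with probability $p$.
2. Compute an optimal matching for $Z^\infty\cup R^\theta$. Let $I\subseteq R\setminus Z$ be the items whose tokens in $R^\theta$ are matched.
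3. Use (K) to choose $Q\subseteq I$ with $|Q|\le s$.

By optimality, $g(Z\cup I)-g(Z\cup I-j)\le\theta$ for each $j\in I$. By supermodularity,
$$\text{when }Q\text{ is added to }Z\text{ item by item, each item raises }g\text{ by at most }\theta.\tag{4}$$
We measure how much of a set $X\subseteq H$ is blocked in a trial by
$$\delta(X)=|X|-\theta^{-1}\,\mathbb E_Rf(X^\theta\mid Z^\infty\cup R^\theta).$$

**Lemma 9 (planting).** Take admissible parameters and $s=32qr+1$. If some $(r,W)$-robust set $X\subseteq H$ has $\delta(X)\le r/8$, then a trial returns value at least $qW/48$ with probability at least $pe^{-32k}/32$.

*Proof.* First consider a modified trial, in which items of $X$ are sampled at rate $q$ and all other items at rate $p$. Put $T=R\cap X$.

For $j\in X$, let $B_j$ be the event $f(j^\theta\mid Z^\infty\cup(R-j)^\theta)=0$. It is independent of the event $j\in T$, and it holds whenever $j\in T\setminus I$. By submodularity, a fresh token on $j$ has zero marginal value when $B_j$ holds. Hence
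$$f(X^\theta\mid Z^\infty\cup R^\theta)\le\theta\Big(|X|-\sum_j\mathbf 1_{B_j}\Big).$$
The left side is at least $f(X^\theta\mid Z^\infty\cup(R\setminus X)^\theta)-\theta|T|$. By submodularity, this has mean at least $\theta(|X|-\delta(X)-q|X|)$. Therefore
$$\mathbb E|T\setminus I|\le q\sum_j\Pr[B_j]\le q(\delta(X)+2qr)\le qr/4 .$$

Define $\tilde v(S)=\min_Y\{v(S\setminus Y)+(W/r)|Y|\}$. This function is monotone and subadditive, and robustness gives $\tilde v(X)\ge W$. Splitting $X$ into $\lceil1/q\rceil$ random classes shows that $\mathbb E\tilde v(T)\ge qW/2$. Put
$$\xi=\tilde v(T)-(W/r)|T\setminus I|.$$
Then $v(T\cap I)\ge\xi$, $\ \mathbb E\xi\ge qW/4$, and $\xi\le(W/r)|T|\le2W$.

By Markov's inequality, $\Pr[j\in T,\ |T|>s]\le q/16$ for each $j\in X$. So outcomes with $|T|>s$ contribute at most $qW/8$ to $\mathbb E\xi$. It follows that
$$\Pr[\xi\ge qW/16,\ |T|\le s]\ge q/32 .$$
On this event, step 3 returns value at least $qW/48$.

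Finally, every sample with $|T|\le s$ is at least $(p/q)^s$ times as likely in the true trial as in the modified one. By (2), $(p/q)^s\ge(p/q)e^{-32k}$. ∎

**The procedure CORE.** Its inputs are a cost function $g$, numbers $a$, $L$ and $\kappa>0$, sizes $x_i\le4n$, and targets $V_i>0$. It is also given a matroid on the agents whose independent sets have total size at most $4n$. Define $r_i,p_i,q_i$ by (1), and put $\theta_i=\kappa/p_i$.

Start with $S=Z=\emptyset$, and process the admissible agents in order of nondecreasing $p_i$. If $S+i$ is independent, run $2^{O(k)}\cdot\mathrm{poly}$ trials with inputs $v_i,Z,p_i,\theta_i$ and $s=32q_ir_i+1$. If a trial returns a set $Q_i$ of value at least $V_i$, add $i$ to $S$ and $Q_i$ to $Z$. The output is the batch $(Q_i)_{i\in S}$.

**Proposition 10.** The batch has cost at most $132\kappa n$. Moreover, the following holds reliably, for all sets $J$ simultaneously. Suppose each $i\in J$ is admissible and unserved, and $S+i$ is independent. Suppose also that these agents have disjoint $(r_i,48V_i/q_i)$-robust sets $X_i\subseteq H$. Then
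$$\sum_{i\in J}x_i\le\frac8L\Big(133n+\frac{g(\bigcup_iX_i)}\kappa\Big).\tag{5}$$

*Proof.* We have $\theta_ir_i=\kappa Lx_i$ and $|Q_i|\le33r_i/L$. Hence $\sum_{i\in S}\theta_i|Q_i|\le132\kappa n$, and (4) gives the cost bound.

Number the agents in processing order. Set $X_i=\emptyset$ outside $J$ and $Q_i=\emptyset$ outside $S$. Let $\delta_i$ be $\delta(X_i)$ at the turn of agent $i$. By Lemma 9, an agent that runs trials is reliably served whenever it has any robust set with $\delta\le r_i/8$. So $\theta_i\delta_i>\kappa Lx_i/8$ for $i\in J$. It suffices to prove
$$\sum_i\theta_i\delta_i\le g\Big(\bigcup_iX_i\Big)+\sum_i\theta_i|Q_i|+\kappa n.\tag{6}$$

Write $\hat X_i=X_i^{\theta_i}$, and let $\hat R_i$ be weight-$\theta_i$ tokens on a rate-$p_i$ sample of $H$. Put
$$P_i=\bigcup_{l<i}(\hat X_l\cup Q_l^\infty),\qquad h_i=\mathbb Ef(\hat R_i\mid P_i).$$
Set $h_i=0$ after the last agent.

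For any fixed token set $P$, we claim that $\mathbb Ef(\hat R_i\mid P)\ge\mathbb Ef(\hat R_{i+1}\mid P)$. Let $\rho=p_i/p_{i+1}\le1$. Raising the weights in $\hat R_{i+1}$ to $\theta_i=\theta_{i+1}/\rho$ multiplies its marginal value by at least $1/\rho$, since that value is convex in the common weight and vanishes at zero. Subsampling at rate $\rho$ then retains at least a $\rho$ fraction in expectation, by submodularity. This proves the claim.

Using submodularity and the claim,
$$\begin{aligned}\theta_i(|X_i|-\delta_i)&\ge\mathbb Ef(\hat X_i\mid P_i\cup\hat R_i)\\&=f(\hat X_i\mid P_i)-h_i+\mathbb Ef(\hat R_i\mid P_i\cup\hat X_i)\\&\ge f(\hat X_i\mid P_i)-h_i+h_{i+1}.\end{aligned}$$
The $h$ terms telescope, and $h_1\le\theta_1p_1|H|\le\kappa n$.

All tokens of $\hat X_{>i}=\bigcup_{l>i}\hat X_l$ have weight at most $\theta_i$. Applying (3) once for each item of $Q_i$ gives
$$f(\hat X_i\mid P_i)+f(\hat X_{>i}\mid P_{i+1})\ge f(\hat X_{\ge i}\mid P_i)-\theta_i|Q_i| .$$
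Summing over $i$ yields $\sum_if(\hat X_i\mid P_i)\ge f(\hat X_{\ge1}\mid\emptyset)-\sum_i\theta_i|Q_i|$. Matching all the tokens shows that $f(\hat X_{\ge1}\mid\emptyset)\ge\sum_i\theta_i|X_i|-g(\bigcup_iX_i)$. These inequalities give (6). ∎

## 5. Max-min allocation: proof of Theorem 1

### 5.1 Setup

Let $\alpha=\lceil C\sqrt{n/k}\,\rceil\ge n^{0.495}$, for a large absolute constant $C$. Guess OPT within a factor of two, and scale so that $2\alpha\le\mathrm{OPT}\le4\alpha$. We will give every agent value at least 1. The algorithm tries all guesses, aborts runs that violate the bounds below, and keeps the best allocation.

An item is *large* for $i$ if it is worth at least 1 to $i$. When building bundles, each agent uses only items that are not large for it.

For $A\subseteq N$ and $X\subseteq M$, consider a maximum matching of $N\setminus A$ to large items outside $X$. Let $\mathrm{def}_X(A)$ be the number of agents of $N\setminus A$ that it leaves uncovered, and write $\mathrm{def}=\mathrm{def}_\emptyset$. Put
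$$g_A(X)=\mathrm{def}_X(A)-\mathrm{def}(A).$$
This is a cost function as in Section 3. Large-item edges have weight 0, and dummies have weight 0 for agents in $A$ and $-1$ otherwise. In particular, enlarging $A$ never increases costs.

The function $J\mapsto\mathrm{def}(A)-\mathrm{def}(A\cup J)$ is the rank function of a matroid $\mathcal N_A$, a contraction of a dual transversal matroid. The same holds with $\mathrm{def}_X$ in place of $\mathrm{def}$.

Our goal is a set $A$ with $\mathrm{def}(A)=0$ whose agents are all served by batches of zero $g_A$-cost. Lemma 6 then returns an assignment of weight zero, so every agent outside $A$ receives a large item. If all $U_Q\ge1$, then
$$\text{each bundle }Q\text{ keeps value at least 1, except with probability }2^{1-U_Q/2}.\tag{7}$$

Let $H$ be the items of a maximum large-item matching. Then $g_A(F)=0$ for all $A$. Let $A^*$ be the agents whose optimal bundle contains no large item, and put $X^*=\bigcup_{i\in A^*}O_i$. The optimal allocation shows that
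$$\mathrm{def}(A^*)=0,\qquad g_A(X^*)\le|A^*\setminus A|.\tag{8}$$
Let $A_F^*=\{i\in A^*:v_i(O_i\cap F)\ge\alpha\}$ and $A_H^*=A^*\setminus A_F^*$. Each $i\in A_H^*$ has $|O_i\cap H|\ge v_i(O_i\cap H)\ge\alpha$. Hence $|A_H^*|\le n/\alpha$.

### 5.2 Sweeps

A *sweep with parameter $d$*, where $1\le d\le n$, gives every agent size $x=\lfloor4n/d\rfloor\ge3n/d$. For each offset $a$ with $n^{0.49}\le r\le x$, it calls CORE with a matroid of rank at most $d$, a cost function of the form $g_A$, and
$$L=L_a=6000(1+a^2),\qquad\kappa=p/2,\qquad V_i=V_a=\frac{q\alpha}{192(1+a^2)} .$$
All these offsets satisfy $|a|=O(\log n)$ and are admissible. Costs are integers and $\theta_i=1/2$, so by (4) every batch has cost zero. By (1),
$$V_a=\Omega\Big(\frac{\min\{\alpha,\ C\sqrt d\,2^{|a|/2}\}}{(1+a^2)^2}\Big),\tag{9}$$
with an implied constant independent of $C$.

**Lemma 11.** Suppose that in every call of a sweep,
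$$g(X^*)\le dr/(16L_a).\tag{10}$$
Let $J\subseteq A_H^*$ consist of agents that, in every call, are unserved and can be added to the served set while keeping it independent. Then $|J|\le d/2$.

*Proof.* At most $d/4$ agents have $|O_i\cap H|>x$. Apply Lemma 8 to $O_i\cap H$ for each other $i\in J$. This gives an offset and an $(r,48V_a/q)$-robust set. Its items are worth less than 1, so $2r\ge\alpha/(4(1+a^2))$. The offset therefore occurs in the sweep.

By (5) and (10), at most $355d/L_a+16g(X^*)/r\le356d/L_a$ agents have offset $a$. Summing over $a$ gives at most $d/4$. ∎

### 5.3 The algorithm

**Step 1: serve most of $A^*$.** Let $t=\lfloor\alpha/(24n^{0.01})\rfloor$. Call PACK $t$ times with unit weights and targets $\alpha$, each time with the free matroid on the agents not yet served. Let $A_0$ be the served agents. Each call serves at least $|A_F^*\setminus A_0|/256$ new agents. Therefore
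$$|A^*\setminus A_0|\le256n/t+n/\alpha=O(n^{0.515}).\tag{11}$$
As in [FH, CFHLZ], colour $F$ randomly with $t$ colours, and let the $c$-th call keep only items of colour $c$. By Lemma 4, with probability $1-o(1)$ all bundles keep value at least $n^{0.01}$. They form one batch of cost zero.

**Step 2: prepare a reserve.** We build a set $E$ of agents, each with a stored bundle of value at least $n^{0.19}$ and zero $g_{A_0}$-cost. Stored bundles may overlap.

Start with all agents whose non-large items in $F$ are worth at least $\alpha$. These include $A_F^*$. Then repeat sweeps with $d=\lceil n^{0.4}\rceil$, cost function $g_{A_0}$, and the uniform matroid allowing any $d$ agents outside $E$. Add the served agents to $E$; by (9), their bundles are valuable enough. Stop when a sweep serves nobody.

Condition (10) follows from (8) and (11). Applying Lemma 11 to the last sweep gives
$$|A^*\setminus E|\le n^{0.4}.\tag{12}$$

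**Step 3: remove the deficiency.** Start with $A=A_0$. While $d=\mathrm{def}(A)>0$, perform a *round*. A round calls PACK with unit weights and targets $\alpha$, and then performs a sweep with parameter $d$. Every call uses the current matroid $\mathcal N_A$. We record its batch and add its served agents to $A$. The cost function in the sweep is chosen as follows.

* If $dr\ge n^{0.52}$, use $g_A$. Condition (10) follows from (8) and (11).
* If $dr<n^{0.52}$, use $g_{A\cup E}$. Condition (10) follows from (8) and (12), since $r\ge n^{0.49}$.

In the second case the batch relies on reserve agents, but it needs only a few of them. Here $d<n^{0.03}$ and $pr\le r^2d/n$. By (2), the union $Z$ of the batch satisfies
$$|Z|\le d(32qr+1)=O(n^{0.04}).$$
Let $A$ be the set at the start of the call. Choosing a matroid basis gives $E'\subseteq E$ with $\mathrm{def}_Z(A\cup E')=\mathrm{def}_Z(A\cup E)$ and $|E'|\le\mathrm{def}_Z(A)\le d+|Z|$. Since $g_{A\cup E}(Z)=0$,
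$$\mathrm{def}_Z(A\cup E')=\mathrm{def}(A\cup E)\le\mathrm{def}(A\cup E').$$
Thus $g_{A\cup E'}(Z)=0$. Add $E'$ to $A$, and record each of its stored bundles as a separate batch. All recorded batches now have zero $g_A$-cost.

**Progress.** Suppose a round ends with set $A'$ and deficiency $d'$. By (8), $\mathcal N_{A'}$ has a basis $J\subseteq A^*$, of size $d'$. This set was independent throughout the round, and each of its agents could be added to every served set.

Lemma 7 gives $|J\cap A_F^*|\le256(d-d')$, and Lemma 11 gives $|J\cap A_H^*|\le d/2$. Hence
$$d'\le(1-1/514)\,d .$$
So there are $O(\log n)$ rounds. The number of reserve batches is $O(n^{0.04}\log^2n)\le n^{0.05}$.

**Step 4: merge.** Assign depths as follows. Choose the additive constants so that each group contributes at most $1/3$ to $\sum_s2^{-\ell_s}$.

* The $O(\log n)$ batches from Step 1 and from PACK get depth $\log\log n+O(1)$. Their bundles have $U_Q\ge n^{0.005}$.
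* The reserve batches get depth $0.05\log n+O(1)$. Their bundles have $U_Q=\Omega(n^{0.19-0.15})$.
* The batch with offset $a$ in the $\tau$-th round *from the end* gets depth $\log(\tau^2(1+a^2))+O(1)$.

Consider a batch in the third group whose round starts with deficiency $d$. It has at most $d$ bundles, and $\tau=O(\log2d)$. By (9),
$$U_Q=\Omega\Big(\frac{\min\{\alpha,\ C\sqrt d\,2^{|a|/2}\}}{\log^6(2d)\,(1+a^2)^5}\Big),\quad\text{so}\quad U_Q\ge\min\{n^{0.4},\ cCd^{1/4}2^{|a|/4}\},$$
where $c>0$ is independent of $C$. For large $C$, all $U_Q$ are at least 1.

Different rounds have different $d$. By (7), the probability that some bundle ends with value below 1 is at most
$$o(1)+\sum_{d\ge1}\sum_{a\in\mathbb Z}2d\cdot2^{-cCd^{1/4}2^{|a|/4}/2}.$$
This is below $1/10$ when $C$ and $n$ are large. Only the number of trials in CORE depends exponentially on $k$. This proves Theorem 1. ∎

## 6. Weighted Nash social welfare: proof of Theorem 2

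Put $x_i=\lceil nw_i\rceil$, so that $w_i\le x_i/n$ and $\sum_ix_i\le2n$. Define
$$\gamma_i=\psi(x_i)+\log^{10}(2x_i)\ge2,\qquad o_i=v_i(O_i),\qquad\tau_i=o_i/\gamma_i,\qquad T=\sum_iw_i\log\tau_i .$$
We show that $\mathbb E\log\mathrm{NSW}\ge T-O(1)$. The theorem then follows from Jensen's inequality.

### 6.1 The algorithm

Join $i$ to every item $j$ of positive value by an edge of weight $w_i\lfloor\log v_i(\{j\})\rfloor$. An assignment exists because $\mathrm{OPT}>0$. Let $H$ be the items of an optimal assignment.

Each agent has a *credit* $u_i$, initially zero. Once $u_i>0$, the agent has a dummy of weight $w_i\log u_i$. Credits only increase, so $g(F)=0$ throughout.

Let $b_0=\lceil\log2m\rceil+3$. Run stages $t=b_0,b_0-1,\dots,1$. At the start of a stage, freeze the graph and compute an optimal dual solution $(y,z)$ of the assignment LP. Thus $z\ge0$, the sum $y_i+z_j$ is at least the weight of edge $ij$, and
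$$y_i\ge w_i\log u_i,\qquad\sum_iy_i+z(M)=\Phi(\emptyset).$$
For all integers $3\le b\le b_0$ and all integer *shifts* $|h|\le2^b$, put
$$L=4^b,\qquad\lambda_i=2^{\lfloor y_i/w_i\rfloor+h},\qquad\ell_a=t+4b+\lceil\log(1+a^2)\rceil .$$
Omit agents with $\lambda_i\notin[2^{-\sigma},2^\sigma]$. Restrict every other agent to items worth at most $\lambda_i$ to it. Then record the following batches.

1. Call PACK $L$ times with weights $x_i$ and targets $12\cdot8^{\ell_0}\lambda_i$. Each call uses the free matroid on the agents not yet served in these $L$ calls. The batches get depth $\ell_0$.
2. For each $|a|\le\log2n$, call CORE with the free matroid, sizes $x_i$, parameters $L(1+a^2)$ and $\kappa=1/n$, and targets $2\cdot8^{\ell_a}\lambda_i$. The batch gets depth $\ell_a$.

At the end of the stage, set $u_i$ to the largest $\lambda_i$ with which $i$ has ever been served, if any.

After the last stage, merge all batches by Lemma 6, using the final graph. The depths are valid because
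$$\sum_{t\ge1}2^{-t}\sum_{b\ge3}(2^{b+1}+1)(4^b+4)2^{-4b}<1 .$$
Each bundle has $U_Q\ge\lambda_i$, and each batch has cost at most 132. An agent assigned to its dummy receives what remains of the bundle that earned its credit. Lemma 6 gives
$$\mathbb E\log\mathrm{NSW}\ge\Phi(\emptyset)-134.\tag{13}$$

### 6.2 Analysis

It remains to show that $\Phi(\emptyset)\ge T-O(1)$ at the end. Since $\Phi(\emptyset)$ never decreases, we may assume that $\Phi(\emptyset)\le T$ at the start of every stage.

Call $i$ *simple* if the best item of $O_i$ is worth at least $o_i/2$. In that case let $\beta_i$ be this item's value, and put $X_i=\emptyset$.

Otherwise, let $X_i$ be $O_i$ without its best item, so that $v_i(X_i)\ge o_i/2$. Let $\nu_i\ge o_i/(2m)$ be the largest item value in $X_i$, and put $\beta_i=\max\{u_i,\nu_i\}$.

Define
$$\Delta_i=\log^+(\tau_i/\beta_i)\le\log2m,\qquad D=\sum_iw_i\Delta_i,\qquad\mu_i=\lfloor\log\beta_i\rfloor .$$
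Simple agents have $\Delta_i=0$. Give each agent the better of its dummy and the best item of $O_i$. This assignment avoids $X^*=\bigcup_iX_i$ and has weight at least $\sum_iw_i\mu_i\ge T-D-1$. Hence
$$\Phi(\emptyset)\ge T-D-1,\qquad\text{and at the start of each stage}\quad g(X^*)\le D+1.\tag{14}$$

The dual solution locates the scales $\mu_i$. The numbers $B_i=y_i+z(O_i)-w_i\mu_i$ are nonnegative and sum to at most $D+1$. If $i$ is not simple, dual feasibility for its dummy and its two best items gives $w_i\mu_i\le y_i+z(O_i)/2$. Therefore
$$|y_i-w_i\mu_i|\le B_i\qquad\text{for every non-simple }i.\tag{15}$$

**Lemma 12.** There is an absolute integer constant $C_1$ with the following property. If stage $t$ starts with value $D$, then for each $3\le b\le b_0$, the agents that end the stage with $\Delta_i>C_1(t+b)+1$ have total weight $O((D+t+b)2^{-b})$.

*Proof.* Call these agents *bad*. They are not simple. For a bad agent, put
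$$\lambda_i^*=2^{\lfloor\log\tau_i\rfloor-C_1(t+b)}.$$
Then $\nu_i<\lambda_i^*\le o_i$, and $i$ is never served with $\lambda_i=\lambda_i^*$ in this stage. By (15), the shift $h_i$ that produces $\lambda_i^*$ satisfies
$$|h_i|\le\Delta_i+B_i/w_i+C_1(t+b)+2,$$
where $\Delta_i$ is taken at the start of the stage. By Markov's inequality, the bad agents with $|h_i|>2^b$ have weight $O((D+t+b)2^{-b})$.

Now fix $|h|\le2^b$. It suffices to show that the bad agents with $h_i=h$ have weight $O((1+D)/L)$, since there are $O(2^b)$ shifts and $L=4^b$. These agents may use all of $X_i$ in the calls for $(b,h)$.

First consider those with $v_i(X_i\cap F)\ge o_i/4$. For large $C_1$, these disjoint sets meet the targets of PACK. Their agents remain unserved through $L$ calls, which together serve total size at most $2n$. By Lemma 7, their weight is at most $512/L$.

The others have $v_i(X_i\cap H)\ge o_i/4$. Those with $|X_i\cap H|>Lx_i$ have weight at most $1/L$. Each remaining agent has at most $x_i$ items in $X_i\cap H$ that are together worth at least $o_i/(4L)$. Lemma 8 gives an offset with $|a|\le\log2x_i$ and $r_i\le x_i$, and an $(r_i,W)$-robust set with
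$$W=\frac{o_i}{16L(1+a^2)} .$$
By (1),
$$\frac{8^{\ell_a}o_i}{q_iW}\le2^{O(t+b)}(1+a^2)^5\max\{1,\,2^{-|a|/2}\psi(x_i)\}\le2^{O(t+b)}\gamma_i .$$
For large $C_1$ this gives $q_iW\ge96\cdot8^{\ell_a}\lambda_i^*$, which is 48 times the target. Moreover, $2r_i\lambda_i^*\ge W$, so $r_i\ge1/q_i\ge L(1+a^2)$. Thus the agent is admissible.

By (5) and (14), the agents with offset $a$ have weight at most $8(134+D)/(L(1+a^2))$. Summing over $a$ completes the proof. ∎

Since $\Delta_i\le\log2m\le b_0$, summing these tail bounds shows that stage $t$ replaces $D$ by at most
$$O(t)+C_1\sum_{b\ge3}\min\{1,\,O((D+t+b)2^{-b})\}=O(t+\log(2+D))\le D/2+O(t).$$
The final value of $D$ is therefore at most $2^{-b_0}\log2m+\sum_{t\ge1}O(t)2^{-t}=O(1)$. Now (13) and (14) give $\mathbb E\log\mathrm{NSW}\ge T-O(1)$.

If a reliable subroutine fails, (13) and $\Phi(\emptyset)\ge T-\log2m-1$ still hold. A total failure probability of $1/\log2m$ thus costs only another $O(1)$. This proves Theorem 2. ∎

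## 7. Submodular valuations: proof of Theorem 3

Let $\alpha=\lceil n^\varepsilon\rceil$ and $h=\lfloor1/\varepsilon\rfloor+1$. Constants may now depend on $\varepsilon$. Scale so that $3\alpha\le\mathrm{OPT}\le6\alpha$, and use the notation of Section 5.1.

We describe a round that reduces $d=\mathrm{def}(A)$ by at least $d/24$. It serves the new agents of $A$ with value $\alpha/\mathrm{polylog}\,n$, using $\mathrm{polylog}\,n$ batches that have zero cost for the enlarged $A$. After $O(\log n)$ rounds we merge all batches at depth $O(\log\log n)$, and (7) proves the theorem.

During a round, delete the agents already served. We may therefore assume $A=\emptyset$.

### 7.1 Paths and packages

Let $\pi_0$ be a maximum large-item matching, with item set $H$. Form a digraph with an arc from each matched agent $i$ to $\pi_0(i)$, and an arc to each agent from each of its other large items.

Compare $\pi_0$ with a matching that gives each agent outside $A^*$ a large item of its optimal bundle. The symmetric difference provides, for each $j\in X^*$, a directed path $P_j$ from $F\cup A^*$ to $j$. These paths are vertex-disjoint, and $P_j$ is trivial when $j\in F$.

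Give $i\in A^*$ *level* 0 if $X_i=O_i\cap F$ is worth at least $\alpha$. Otherwise its level is the least $l\ge1$ for which
$$X_i=\{j\in O_i\cap H: P_j\text{ starts in }F\text{ or at an agent of level}<l\}$$
is worth at least $\alpha$.

An agent without a level $\le l$ has more than $\alpha$ items whose paths start at agents without a level $\le l-1$. So at most $n/\alpha^l$ agents lack a level $\le l$. Hence all levels are at most $h$.

Define vertex sets recursively. Let $T(j)=P_j\cup T(i')$ if $P_j$ starts at agent $i'$, and $T(j)=P_j$ otherwise. Let $T(i)=\bigcup_{j\in X_i}T(j)$. Each agent starts at most one path, so this recursion follows a forest. The last union is therefore disjoint, and each vertex lies in at most $h+1$ of the sets $T(i)$.

A *package* consists of a set $S$ of agents, one bundle for each, and a path from $F\cup S$ to each item of each bundle. Each bundle lies entirely in $F$ or entirely in $H$. Bundles and paths may overlap. The *value* of the package is its least bundle value. The *load* of a vertex is the number of paths containing it. Under vertex prices $c$, the package has price $\sum_vc(v)\,\mathrm{load}(v)$.

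**Lemma 13.** For each $l\le h$ there is a polynomial-time procedure that takes an agent $i$ and positive prices $c$. Any package it returns contains $i$, has value at least $\alpha/(12\cdot2^l)$, and has loads at most $\lambda_l=O(\log^ln)$. If $i\in A^*$ has level at most $l$, it reliably returns a package of price at most $K_l\,c(T(i))$, where $K_l=O(1)$.

Moreover, we can reliably find a package of value $\Omega(\alpha)$ and loads $O(\log^{h+1}n)$ whose agents have rank at least $d/12$ in $\mathcal N_\emptyset$.

*Proof.* For $l=0$, apply (K) in $F$ with budgets that are powers of two, and take the cheapest result of value at least $\alpha/3$. This gives $\lambda_0=1$ and $K_0=2$.

Suppose procedure $l$ is available. An *offer* for an agent is a package containing it. An offer for $j\in H$ is a possibly empty package, together with a path to $j$ from $F$ or from an agent of that package. For any prices, we find offers using procedure $l$ and shortest paths.

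We treat two cases together, each with a submodular function $\phi$ on at most $n$ elements.

* For an agent $i$ of level $l+1$, take $\phi=v_i$ on $H$, with $G^*=X_i$ and $W=\alpha$.
* For the last assertion, take $l=h$ and let $\phi$ be the rank function of $\mathcal N_\emptyset$, with $G^*=A^*$ and $W=d$. The prices $c$ are arbitrary.

In both cases $\phi(G^*)\ge W$. Under any prices $c'$, the offer found for $e\in G^*$ has price at most $K_l\,c'(T(e))$.

Guess a power of two $b$ with $b/2\le\sum_{e\in G^*}c(T(e))\le b$, and put $K=(h+2)K_l$. Given a probability vector $\pi$ on the vertices, find offers at prices $c/b+\pi$. The offers for $G^*$ have total price at most $K$. So (K) finds a set of $\phi$-value at least $W/3$ whose offers have total price at most $K$. By Lemma 5(a), we obtain a list of such sets, each of $c$-price at most $Kb$, with mean load at most $2K$ at every vertex.

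Independently for each element $e$, choose a uniformly random member of the list. If it contains $e$, select $e$ with that offer. Lemma 5(b), applied to $\min\{\phi,W\}$, shows that the selected set has value at least $W/12$ with probability at least $1/12$. Its $c$-price exceeds $50Kb$ with probability at most $1/50$.

Call a vertex *overloaded* if its load exceeds $\lambda_{l+1}=C'(\lambda_l+1)\log n$, for a large constant $C'$. Each element contributes load at most $\lambda_l+1$. By Chernoff's bound, a fixed vertex is overloaded with probability at most $n^{-6}$, even conditional on the choice for any one element.

We avoid a union bound over all $m$ items as follows. The selected offers have $O(n^3)$ nontrivial paths, each with $O(n)$ vertices. With probability $1-O(n^{-2})$, none of these paths meets an overloaded vertex.

Next, delete all overloaded items from the bundles in $F$. A submodular valuation has a nonnegative additive lower bound that is tight on any given bundle. So each of these at most $n^2$ bundles loses half its value with probability at most $2n^{-6}$.

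All the requirements hold together with probability at least $1/20$. They can be checked, so we repeat until they hold. Take the union of the selected offers, keeping one bundle per agent. In the second case this is the required package. In the first case, give the selected items to $i$, and set $K_{l+1}=100K$. Procedure $l+1$ returns the cheapest package found over all $b$ and by procedure $l$.

The recursion has constant depth, so the running time is polynomial. ∎

### 7.2 From a package to batches

Take the final package, with agent set $S$, value $V=\Omega(\alpha)$, and loads at most an integer $\lambda=\mathrm{polylog}\,n$.

The item sets that are ends of vertex-disjoint paths from $F\cup S$ form a matroid, a gammoid. Regard repeated occurrences of an item as parallel elements. By Menger's theorem, any $t$ item occurrences in the bundles have rank at least $t/\lambda$. By the matroid partition theorem [Ed], we can split all occurrences into $\lambda$ independent sets $Z_1,\dots,Z_\lambda$.

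Shifting $\pi_0$ along the paths for $Z_s$ frees $Z_s$ and unmatches only agents of $S$. Hence $g_S(Z_s)\le d$.

The function $g_S$ is the nullity function of a dual transversal matroid. So while some $Z_s$ has positive cost, we can delete an item that lowers its cost by one. Whenever an agent has lost at least $V/2$ items, remove it from $S$. Each removal raises each cost by at most one.

If $e$ agents are removed in total, then $eV/2\le\lambda(d+e)$. For large $n$ this gives $e\le d/24$. The remaining set $S$ has rank at least $d/24$, and all the sets $Z_s$ have zero cost.

Each remaining agent retains value at least $V/2$, and hence value at least $V/(2\lambda)$ within some $Z_s$. Keep that part as its bundle. These $\lambda$ batches complete the round and prove Theorem 3. ∎

## References

* **[BBKS]** S. Barman, U. Bhaskar, A. Krishna, R. G. Sundaram. Tight approximation algorithms for p-mean welfare under subadditive valuations. ESA 2020.
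* **[BDO]** A. Badanidiyuru, S. Dobzinski, S. Oren. Optimization with demand oracles. *Algorithmica*, 2019. arXiv:1107.2869.
* **[BMR]** É. Bamas, S. Morell, L. Rohwedder. The submodular Santa Claus problem. arXiv:2407.04824.
* **[BS]** N. Bansal, M. Sviridenko. The Santa Claus problem. STOC 2006.
* **[CCK]** D. Chakrabarty, J. Chuzhoy, S. Khanna. On allocating goods to maximize fairness. FOCS 2009. arXiv:0901.0205.
* **[CFHLZ]** Y. Chen, Y. Feng, W. Hu, S. Li, R. Zhang. Santa Claus and weighted Nash social welfare with subadditive valuations. arXiv:2611.05229.
* **[CVZ]** C. Chekuri, J. Vondrák, R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. FOCS 2010.
* **[Ed]** J. Edmonds. Minimum partition of a matroid into independent subsets. *J. Res. Nat. Bur. Standards*, 1965.
* **[Fe]** U. Feige. On maximizing welfare when utility functions are subadditive. *SIAM J. Comput.*, 2009.
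* **[FH]** U. Feige, S. Huang. Concentration and maximin fair allocations for subadditive valuations. 2025.
* **[FHLZ]** Y. Feng, Y. Hu, S. Li, R. Zhang. Constant approximation for weighted Nash social welfare with submodular valuations. STOC 2025.
* **[GKK]** J. Garg, P. Kulkarni, R. Kulkarni. Approximating Nash social welfare under submodular valuations through (un)matchings. SODA 2020.
* **[PST]** S. Plotkin, D. Shmoys, É. Tardos. Fast approximation algorithms for fractional packing and covering problems. *Math. Oper. Res.*, 1995.
* **[SF]** Z. Svitkina, L. Fleischer. Submodular approximation: sampling-based algorithms and lower bounds. *SIAM J. Comput.*, 2011.
* **[Sh]** L. S. Shapley. Complements and substitutes in the optimal assignment problem. *Naval Res. Logist. Quart.*, 1962.
* **[Sv]** M. Sviridenko. A note on maximizing a submodular set function subject to a knapsack constraint. *Oper. Res. Lett.*, 2004.
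* **[Ta]** M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81, 1995.
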